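# Weyl laws for the quasinormal modes of black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of scalar quasinormal frequencies of modulus at most $R$ is $C_WR^3+o(R^3)$, with $C_W>0$, for every subextremal Kerr–de Sitter black hole and for the Schwarzschild black hole. For every subextremal Kerr black hole we prove the corresponding law in sectors reaching arbitrarily close to the branch cut, and the sharp order $R^3$ for the total count. The constant is a complex Monge–Ampère integral of classical actions.

## 1. Results

Strohmaier and Zelditch [SZ1, SZ2] developed spectral geometry for spatially compact stationary spacetimes, starting from a Weyl law. In [SZ2] they expect such theorems to extend to resonances of non-compact spacetimes, and they note that the ergoregion puts Kerr outside their framework. For black holes the resonances are the quasinormal frequencies. Jaramillo et al. [J+] conjectured that their counting function is asymptotic to a constant times $R^3$.

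The best previous results are these.

- Sá Barreto–Zworski [SBZ] and Dyatlov [D1, D2] describe the frequencies in strips of bounded width.
- Jézéquel [Je] proves the bound $O(R^3)$ for Schwarzschild–de Sitter, and leaves even slow rotation open.
- Hitrik–Zworski [HZ] for Schwarzschild–de Sitter, and Stucker [S2] for Schwarzschild, prove asymptotics in a sufficiently thin sector along the real axis.

To my knowledge, asymptotics of the full counting function were not known for any of these spacetimes, and no polynomial upper bound for it was known with rotation.

### Setting

Let $M>0$, $\Lambda\ge0$, $a\in\mathbb R$, $\alpha=\Lambda a^2/3$, $b=1+\alpha$, and
$$\Delta(r)=(r^2+a^2)(1-\Lambda r^2/3)-2Mr,\qquad D(x)=(1-x^2)(1+\alpha x^2).$$
*Subextremal* means that the roots of $\Delta$ are real and simple. For $\Lambda>0$ they are $r_-<0\le r_C<r_e<r_c$. For $\Lambda=0$ they are $r_C<r_e$, and we put $r_c=\infty$. With $x=\cos\vartheta$,
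$$(r^2+a^2x^2)\Box=\partial_r\Delta\partial_r+\partial_xD\partial_x-\frac{b^2}{\Delta}\big((r^2+a^2)\partial_t+a\partial_\phi\big)^2+\frac{b^2}{D}\big(a(1-x^2)\partial_t+\partial_\phi\big)^2 .$$

Frequencies $\sigma\in\mathcal D$ refer to the Killing field $\partial_t+\Omega\partial_\phi$.

- For $\Lambda>0$ we follow Petersen–Vasy [PV]. Here $\Omega=a/(r_0^2+a^2)$ for any fixed $r_0\in[r_e,r_c]$, $\mathcal D=\mathbb C$, and modes are smooth across both future horizons.
- For $\Lambda=0$ we follow Stucker [S1]. Here $\Omega=0$, $\mathcal D=\{\sigma\neq0:-\pi/2<\arg\sigma<3\pi/2\}$, and modes are smooth across the future horizon and square integrable after complex scaling.

Let $\mathcal P(\sigma)$ be the spectral family of $\Box$. The multiplicity of $\sigma_0$ is the usual algebraic one. It is the dimension of the space of finite sums $\psi(\sigma)=\sum_{j\ge1}\psi_j(\sigma-\sigma_0)^{-j}$, with each $\psi_j$ satisfying these conditions, for which $\mathcal P(\sigma)\psi(\sigma)$ is regular at $\sigma_0$.

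Let $N(R)$ count the frequencies with $1\le|\sigma|\le R$, with multiplicity. Let $N(R;I)$ count those for which also $\sigma/|\sigma|\in I$.

**Theorem.** *For all subextremal parameters there is a finite positive measure $\kappa$ on $\mathcal D\cap S^1$ whose support contains $1$, with total mass $C_W>0$, such that the following hold as $R\to\infty$.*

1. *If $\Lambda>0$, or if $\Lambda=a=0$, then $N(R)=C_WR^3+o(R^3)$.*
2. *In all cases, $N(R;I)=\kappa(I)R^3+o(R^3)$ for every compact arc $I\subset\mathcal D\cap S^1$ whose endpoints are not atoms of $\kappa$.*
3. *If $\Lambda=0$ and $a\ne0$, then $(C_W+o(1))R^3\le N(R)\le CR^3$.*

*The constant is*
$$C_W=\frac23\int_{\mathcal D\times\mathbb C}|\sigma|^{-3}\,dd^cf\wedge T,$$
*where $f$ is the radial action (5.1), and $T$ is $dd^c$ of the corresponding angular action, or is given by (5.2) when $a=0$.*

For rotating Kerr I do not exclude that a positive proportion of the frequencies accumulates in the direction of the branch cut. This is why part 3 is weaker than part 1.

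### Method and standard tools

The frequencies come from common zeros of a radial and an angular Wronskian in two complex variables. We compute the growth rate of each Wronskian using flat geodesics. The principle that transverse measure governs WKB growth is known from [GMN] and [Du].

Growth rates alone do not determine the number of common zeros, because intersection of currents is discontinuous. The main step is to show that the possible defect is a nonnegative superharmonic function of $\sigma$ which vanishes high in the upper half-plane.

We normalize $dd^c\log|F|=[F=0]$, write $\pi(\sigma,\lambda)=\sigma$, and abbreviate plurisubharmonic to psh. We use two standard facts.

**(P1)** [Hö, §3.2] On a connected domain, a sequence of psh functions that is locally bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ to a psh function $f$. Along that subsequence, $\limsup\sup_{\mathcal K}(f_h-\varphi)\le0$ for compact $\mathcal K$ and continuous $\varphi\ge f$.

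**(P2)** [BT] If $f,g$ are locally bounded and psh in $\mathbb C^2$, then $dd^c(f\,dd^cg)$ gives no mass to pluripolar sets.

## 2. Separation of variables

Let $h>0$, $k\in h\mathbb Z$ and $\omega=\sigma+\Omega k$. Consider modes with the factor $e^{i(k\phi-\omega t)/h}$. They have frequency $\sigma/h$ and azimuthal number $m=k/h$. Put
$$K=b\big((r^2+a^2)\omega-ak\big),\qquad H=b\big(k-a\omega(1-x^2)\big).$$
With separation constant $\lambda/h^2$, the radial and angular equations are
$$(hp\,\partial_z)^2u=Pu,\qquad (z,p,P)=(r,\Delta,\lambda\Delta-K^2)\ \text{ or }\ (x,D,H^2-\lambda D).\tag{2.1}$$

We record three facts.

**(F1)** If $\deg p=4$, all solutions are holomorphic at infinity. Indeed, in $\zeta=1/z$ the equation is $\hat pu''+(\hat p'-2\hat p/\zeta)u'+\hat Vu=0$, with $\hat p(0)\neq0$ and $\hat p'(0)=\hat V'(0)=0$. The exponents are $0$ and $3$, and the recursion produces no logarithm.

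**(F2)** The monodromy is $\pm$ a unipotent matrix at $x=\pm1$, where the exponents are $\pm m/2$. The same holds at $r=0$ when $a=0$, where the exponents are $0,0$.

**(F3)** For real parameters and $\lambda>0$, the radial $P$ has at most three positive roots, counted with multiplicity, because it has no cubic term.

Let $\zeta$ be the distance to a finite end of $(r_e,r_c)$ or $(-1,1)$. The boundary condition there is that $\zeta^{-c/h}u$ be smooth. Here $c=-iK(r_j)/|\Delta'(r_j)|$ at a horizon $r_j$, and $c=|k|/2$ at $x=\pm1$. Define solutions $u_1,u_2$ at the left and right ends by
$$u_j=\frac{h^{-2c/h}}{\Gamma(1+2c/h)}\,\zeta^{c/h}(1+O(\zeta)).\tag{2.2}$$
They extend to entire functions of $(\sigma,\lambda)$.

If $r_c=\infty$, take instead $u_2\sim e^{i\sigma r/h}r^{2iM\sigma/h-1}$ along $\arg r=\pi/2-\arg\sigma$, continued along a large circle to the positive axis. This solution is holomorphic for $\sigma$ in the logarithmic cover of $\mathbb C\setminus0$. In Sections 3 and 4, when $\Lambda=0$, we allow $\sigma$ to range over that cover.

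Let $F_h(\sigma,\lambda)$ and $G_h(\sigma,\lambda)$ be the radial and angular Wronskians $hp(u_1'u_2-u_1u_2')$. Set
$$f_h=h\log|F_h|,\qquad g_h=h\log|G_h|,\qquad T_h=dd^cg_h .$$

The angular operator is $\mathcal A(\sigma)=-h^2\partial_xD\partial_x+H^2/D=\mathcal A(0)+V$, where
$$V=\frac{a^2b^2\sigma^2(1-x^2)-2ab\sigma H_0}{1+\alpha x^2},\qquad H_0=H|_{\sigma=0}.$$
Since $0\le a\Omega<1$, we have $\mathcal A(0)\ge c_0k^2$ for some $c_0>0$. The numerical range therefore gives
$$\{G_h=0\}\subset\mathcal N_k:=\big\{(\sigma,\lambda):\lambda\in[c_0k^2,\infty)+\operatorname{conv}V([-1,1])\big\}.\tag{2.3}$$

**Lemma 1.** *$F_h=0$ if and only if a nonzero radial solution satisfies both boundary conditions. The multiplicity of $\sigma_0/h$ is the sum, over $k$ and over common zeros $(\sigma_0,\lambda_0)$ of $F_h$ and $G_h$, of*
$$\operatorname{ord}_{\sigma_0}\prod_jF_h(\sigma,\lambda_j(\sigma)),$$
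*where $\lambda_j(\sigma)$ are the zeros of $G_h(\sigma,\cdot)$ near $\lambda_0$, with multiplicity.*

*Proof.* On each Fourier mode the spectral family is, up to an invertible factor, $\mathcal L(\sigma)-\mathcal A(\sigma)$ with $\mathcal L$ a radial operator. The eigenvalues of the self-adjoint operator $\mathcal A(0)$ grow quadratically, and $V$ is bounded. Hence the resolvent of $\mathcal A(\sigma_0)$ tends to zero on a sequence of large circles. By the maximum principle, a vector annihilated by all its Riesz projections is zero.

The multiplicity is therefore a sum over $k$ and over eigenvalues $\lambda_0$. In each term, $\mathcal A(\sigma)$ is replaced by a holomorphic matrix $B(\sigma)$.

Consider the scalar equation $(\mathcal L(\sigma)-\lambda)\tilde u=0$. At a horizon, a smooth solution is a convergent power series. The $n$th recursion relation has leading coefficient $n(n+2c/h)$. For large $n_0$, the solution is thus given by its coefficients of order $0,\dots,n_0$, subject to $n_0$ relations. At an infinite end it is given by one coefficient, that of $u_2$.

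Adding the two matching conditions yields a square holomorphic matrix $\mathsf E(\sigma,\lambda)$. Triangular elimination and the identity
$$\Gamma(1+2c/h)^{-1}=\Gamma(n_0+1+2c/h)^{-1}\prod_{n=1}^{n_0}(n+2c/h)$$
show that $\det\mathsf E$ is $F_h$ times a nonvanishing function.

The same reduction applies when $\lambda$ is replaced by $B(\sigma)$ and the unknowns are polar parts at $\sigma_0$. By the Smith normal form, the multiplicity is $\operatorname{ord}\det\mathsf E(\sigma,B(\sigma))$. This is the order of the product of $F_h$ over the eigenvalues of $B(\sigma)$. Finally, the reduction applied to the angular equation in the variable $\lambda$ identifies these eigenvalues with the zeros of $G_h$, with multiplicity. ∎

By the Poincaré–Lelong formula,
$$\nu_{h,k}:=\pi_*dd^c(f_hT_h)=h^2\sum\delta_{h\sigma_j},\tag{2.4}$$
where the sum runs over the frequencies $\sigma_j$ of azimuthal number $k/h$.

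## 3. WKB estimates

For either equation (2.1), put $y=\sqrt P$, $\theta=y\,dz/p$ and $Z=\int\theta$. The quadratic differential $q=\theta^2$ defines a flat metric $|\theta|$. A direction is *vertical* if $\operatorname{Re}\theta=0$.

A path avoiding the zeros and poles of $q$ is *progressive* for a branch $\theta$ if $\operatorname{Re}\theta\ge\epsilon|\theta|$ along it, for some $\epsilon>0$. A compact progressive path stays progressive when the parameters are perturbed.

Set $U_\pm=\sqrt y\,(u\pm h\partial_Zu)$, $w=U_-/U_+$ and $\xi=pP'/(4y^3)$. Then
$$\partial_ZU_\pm=\pm h^{-1}U_\pm+\xi U_\mp,$$
$$\partial_Zw=-2h^{-1}w+\xi(1-w^2),\qquad \partial_Z\log U_+=h^{-1}+\xi w .\tag{3.1}$$
We say that $u$ *follows* $\theta$ at a point if $w\to0$ there as $h\to0$. Equivalently, $hpu'/u=y(1+o(1))$.

**Lemma 2.** *On a progressive path on which $\xi$ is bounded, suppose $|w|\le A$ initially. Then, for small $h$ and at flat distance $s$,*
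$$|w|\le Ae^{-2\epsilon s/h}+Ch\sup|\xi|,$$
*with the supremum taken over the part already traversed. On any compact path avoiding zeros and poles, $|U_+|+|U_-|$ grows by at most a factor $C\exp(h^{-1}\int|\operatorname{Re}\theta|)$.*

*Proof.* By (3.1), $\frac{d}{ds}|w|\le-2\epsilon|w|/h+|\xi|(1+|w|^2)$. For small $h$ this keeps $|w|\le\max(A,1)$, and integration gives the first claim. The second is Gronwall's inequality. ∎

So a solution that follows $\theta$ continues to do so along a compact progressive path, and $h\log|u|$ increases by $\int\operatorname{Re}\theta+o(1)$.

**Lemma 3.** *Suppose $c\notin(-\infty,0]$ at a finite end. On a fixed punctured neighbourhood of that end, $u_j$ follows the branch $\theta_j$ with residue $c$, and $h\log|u_j|\to\operatorname{Re}A_j$, where*
$$dA_j=\theta_j,\qquad A_j=c\log\zeta-2c(\log2c-1)+O(\zeta).$$
*At an infinite end the same holds on $\{|r|\ge R_0,\ 0\le\arg(\sigma r)\le\pi\}$, with $A_2=i\sigma r+2iM\sigma\log r+o(1)$. The convergence is locally uniform in the point and the parameters.*

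*Proof.* Choose $\beta$ with $\operatorname{Re}\beta>0$ and $\operatorname{Re}(c\beta)>0$. The spirals $\zeta_0e^{\beta t}$, $t\le0$, are progressive for small $\zeta_0$. On them $\xi=O(|\zeta|)$, and $w\to0$ as $t\to-\infty$.

At infinity use the rays $r+it/\sigma$, $t\ge0$, traversed inward. On them $\xi=O(1/|r|)$, and $w\to0$ as $t\to\infty$.

In both cases Lemma 2 gives $w=O(h)$ and $\int|\xi w\,dZ|=O(h)$. Now integrate (3.1), and apply Stirling's formula to (2.2). ∎

Suppose a progressive path $\gamma$, in the homotopy class of the real interval, joins points $z_1,z_2$ of these two end regions. Suppose its branch is $\theta_1$ at $z_1$ and $-\theta_2$ at $z_2$. At $z_2$ the Wronskian is $yu_1u_2(2+o(1))$. Hence, uniformly for nearby parameters,
$$h\log|\text{Wronskian}|=\operatorname{Re}A_1(z_1)+\operatorname{Re}A_2(z_2)+\int_\gamma|\operatorname{Re}\theta|+o(1).\tag{3.2}$$

**Corner rule.** Three vertical rays leave a simple zero of $q$. They bound three sectors of flat angle $\pi$, any two of which are adjacent. A path that arrives at the zero through one sector and leaves through another can be moved off the zero, so that it crosses their common ray progressively. This does not change $\int|\operatorname{Re}\theta|$.

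## 4. Zero-free regions and the upper bound

**Lemma 4.** *Fix $C$.*

*(a) There are $\epsilon,\tau_0>0$ with the following property. Let $\mathcal C=\bigcup_{\tau>\tau_0}\{|\sigma-i\tau|<\epsilon\tau\}$. For $|k|\le C$, formula (3.2) holds for $F_h$ near every point of $\mathcal N_k$ with $\sigma\in\mathcal C$.*

*(b) There is $\epsilon>0$ such that $F_1\ne0$ whenever*
$$\operatorname{Re}\lambda>1/\epsilon,\qquad|\operatorname{Im}\lambda|+|\sigma|^2<\epsilon\operatorname{Re}\lambda,\qquad k^2\le C\operatorname{Re}\lambda,$$
*and $|\arg\sigma|\le C$ if $\Lambda=0$.*

*Proof.* (a) By (2.3), $\operatorname{Re}\lambda\ge-\tau^2(a^2b^2+O(\epsilon+\tau_0^{-1}))$. Since $\Delta<r^2+a^2$, we get $\operatorname{Re}P>0$ on $[r_e,r_c]$. The real interval is then progressive, with the required branches at its ends.

(b) Suppose not, and rescale with $h=(\operatorname{Re}\lambda)^{-1/2}$. We obtain solutions $u\ne0$ satisfying both boundary conditions, with $h\to0$ and $(\sigma,k,\lambda)\to(0,k_0,1)$.

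The limit of $P$ is $P_0=\Delta-K_0^2$. Here $K_0=b\Omega k_0(r^2-r_0^2)$ if $\Lambda>0$, and $K_0=-ak_0$ if $\Lambda=0$. So $P_0\le0$ at the horizons, while $P_0>0$ somewhere in $(r_e,r_c)$. By (F3), $P_0$ is positive on a single subinterval $J$. Its only zeros in $[r_e,r_c]$ are simple ones at the finite ends of $J$.

Let $\theta$ be the branch that is positive on $J$ in the limit. We claim that the left boundary condition forces $u$ to follow $\theta$ on $J$.

If $K_0(r_e)\ne0$, Lemma 3 applies, and the segment from $r_e$ to $J$ is vertical. Start slightly off this segment, on the side where $\operatorname{Re}A_1$ is smaller. Move progressively to the endpoint of $J$, and enter $J$ by the corner rule.

If $K_0(r_e)=0$, the limiting $q$ has a simple pole at $r_e$. Its primitive $Z=\int_{r_e}\theta$ is a coordinate on the local double cover. Suppose $u$ does not follow $\theta$ at a point $Z=t$ with $t>0$ small. Along a subsequence, the variable $w$ for the branch $-\theta$ is bounded there. The segments from $t$ to $\pm it$ are progressive for $-\theta$. They end at the same value of $r$ with opposite values of $y$. But $u'/u$ is single-valued around $r_e$, which contradicts Lemma 2. This proves the claim.

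In the same way, the condition at a finite $r_c$ forces $u$ to follow $-\theta$ on $J$.

If $\Lambda=0$, use the ray $\arg r=\pi/2-\arg\sigma$, $|r|\ge R_0$, with $R_0$ large and fixed. On it
$$P=r^2(1+|\sigma r|^2)\big(1+O(R_0^{-1})+o(1)\big),\qquad rP'=O(P).$$
So the ray is uniformly progressive inward, with $\xi$ bounded. Continue along a logarithmic spiral to $r=R_0/2$. The branch on this spiral is close to $-dr/r$, so again $u$ follows $-\theta$ at a point of $J$.

In either case this contradicts the claim. ∎

On $\mathcal N_k$ we have $\lambda=\lambda'+O(|\sigma||k|+|\sigma|^2)$ with $\lambda'\ge c_0k^2$. Part (b) therefore gives the following.

**(Z)** For $\sigma$ in a compact set there is $L$ such that, for all $k$ and all $h\le1$, $F_h$ has no zeros in a fixed neighbourhood of $\mathcal N_k\cap\{|\lambda|\ge L\}$. In particular, $\lambda$ and $k$ are bounded at common zeros of $F_h$ and $G_h$.

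**Lemma 5.** *For bounded $k$, the families $f_h$ and $g_h$ are locally bounded above and relatively compact in $L^1_{\rm loc}$ as $h\to0$.*

*Proof.* At a finite end, $\tilde u=\zeta^{-c/h}u$ satisfies
$$\zeta\tilde u''+(1+2c/h+\zeta B_1)\tilde u'+h^{-2}B_2\tilde u=0,$$
with $B_1,B_2$ bounded and holomorphic on a fixed disc. For a small fixed $\varrho$, the sums $s_n=\sum_{j\le n}|\tilde u_j|\varrho^j$ of Taylor coefficients satisfy
$$s_n\le\Big(1+\frac{C(n+h^{-2})}{n\,|n+2c/h|}\Big)s_{n-1}.$$
Take $n_0=\lceil C_1/h\rceil$ with $C_1$ large. The factors with $n>n_0$ are at most $2$. The product of the others, times the normalization in (2.2), is at most
$$\frac{(C'h^{-2})^{n_0}\,|h^{-2c/h}|}{n_0!\,|\Gamma(n_0+1+2c/h)|}=e^{O(1/h)}.$$
Together with Lemma 3 at an infinite end and Gronwall's inequality in the interior, this gives the upper bounds.

By (P1), it remains to find lower bounds at one point. For $f_h$ use Lemma 4(a).

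For $g_h$ take $\sigma=0$, and $\lambda$ so negative that $P\ge b^2k^2+D$ on $[-1,1]$. In the variable $x_*=\int_0^xdx/D$ the equation is $u''=h^{-2}Pu$. Comparison with constant coefficients gives $u_1\ge e^{-C/h}e^{b|k|x_*/h}$. Integrating the equation gives $u_1'(0)\ge e^{-C'/h}$. By symmetry $G_h=2hu_1(0)u_1'(0)$, and the bound follows. ∎

**Proposition 6.** *For bounded $k$, the currents $T_h$ and $f_hT_h$ and the measures $\nu_{h,k}$ have locally uniformly bounded mass as $h\to0$. Moreover $N(R)=O(R^3)$.*

*Proof.* For $T_h$ this follows from Lemma 5.

Let $\mathcal K$ be a compact set of frequencies and $\mathcal B\Subset\mathcal C$ a disc. Choose a smooth, relatively compact, connected domain $\mathcal U$ containing $\mathcal K\cup\overline{\mathcal B}$. Take its Green function with pole in $\mathcal B$, smooth it near the pole, and subtract a small constant. The result $\psi$ is harmonic off $\mathcal B$, positive on $\mathcal K$, and negative near $\partial\mathcal U$.

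Take any $L$ large enough for (Z) on $\overline{\mathcal U}$, and a cutoff $\chi\ge0$ equal to $1$ on $\{|\lambda|\le L\}$. Let $\beta$ be smooth and convex, zero on $(-\infty,0]$, with $\beta'>0$ on $(0,\infty)$. For small $\epsilon$,
$$\Phi=\chi(\lambda)\,\beta\big(\psi(\sigma)+\epsilon(|\sigma|^2+|\lambda|^2)\big)$$
has compact support in $\mathcal U\times\mathbb C$. Let $f_h\le A$ there, and put $f_{h,n}=\max(f_h,-n)$. Then
$$0\le\int\Phi\,dd^c(f_{h,n}T_h)=\int(f_{h,n}-A)\,dd^c\Phi\wedge T_h .$$

Where $\sigma\in\overline{\mathcal B}$, $f_h$ is bounded on $\operatorname{supp}T_h\cap\operatorname{supp}\Phi$ by Lemma 4(a). The same holds where $|\lambda|\ge L$, because $f_h$ is pluriharmonic nearby by (Z) and bounded in $L^1_{\rm loc}$. These regions contribute $O(1)$.

Elsewhere $\Phi$ is psh, and strictly so over $\mathcal K$, so the integrand is nonpositive. Letting $n\to\infty$ bounds the mass of $f_hT_h$ on $\mathcal K\times\{|\lambda|\le L\}$. The positive measures $dd^c(f_hT_h)$ are then locally bounded, and so are the $\nu_{h,k}$, by (Z).

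Only $O(1/h)$ values of $k$ contribute. Hence $h^{-1}\mathcal K$ contains $O(h^{-3})$ frequencies. Summing over dyadic annuli gives $N(R)=O(R^3)$. ∎

## 5. The limits of the Wronskians

In Sections 5–7 we take $k=1$ and $h=1/m\to0$, unless stated otherwise. Let $\mathcal D^\circ$ be $\mathcal D$ with the following finitely many vertical lines removed:

- $\operatorname{Re}\sigma=0$;
- $\operatorname{Re}K(r_j)=0$, for each nonzero root $r_j$ of $\Delta$;
- $\operatorname{Re}H(i/\sqrt\alpha)=0$, if $\alpha>0$.

We treat the radial equation for all $a$, and the angular equation for $a\ne0$. Over $\mathcal D^\circ$ the roots of $p$ are double poles of $q$ at which $\theta$ has non-real residue, with two exceptions. At $x=\pm1$ the residue is $\pm\frac12$. At $r=0$, when $a=0$, the pole is at most simple. If $\Lambda=0$, there is also a pole of order four at infinity.

Let $E$ be the set of $(\sigma,\lambda)$ for which one of these polynomials $P$, viewed as a binary quartic, has a multiple root. It is an algebraic curve, since for $\sigma\neq0$ the roots are simple when $\lambda$ is large.

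Off $E$, the curve $\Sigma:y^2=P$ is a torus. A cycle $v$ on $\Sigma$ avoiding the poles of $\theta$ has a period $Z_v=\oint_v\theta$, locally holomorphic in $(\sigma,\lambda)$. Call $v$ and $Z_v$ *essential* if $v\ne0$ in $H_1(\Sigma;\mathbb Q)$. In that case
$$\partial_\lambda Z_v=\pm\tfrac12\oint_vdz/y\ne0 .$$

**Proposition 7.** *The functions $f_h$ converge in $L^1_{\rm loc}(\mathcal D\times\mathbb C)$ to a psh function $f$ that is locally bounded on $\mathcal D^\circ\times\mathbb C$. Near each point of $(\mathcal D^\circ\times\mathbb C)\setminus E$, the convergence is locally uniform off finitely many hypersurfaces $\operatorname{Re}Z_v=0$ with $v$ essential. If $a\ne0$, the same holds for $g_h$, with limit $g$.*

*Proof.* Fix parameters in $(\mathcal D^\circ\times\mathbb C)\setminus E$. Remove the poles of $q$ from the sphere, pass to the universal cover, and complete it in the metric $|\theta|$. Call the result $X$. By (F1), solutions of (2.1) are single-valued on the cover.

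The space $X$ is flat, with cone angle $3\pi$ over the zeros and infinite cone angle over a simple pole. By the Cartan–Hadamard theorem [BH, II.4.1] it is CAT(0). Thus local geodesics are minimizing, and the angles of a triangle are at most those of its Euclidean comparison triangle. A geodesic is a finite chain of straight segments meeting at angles at least $\pi$ on both sides.

A small neighbourhood of a double pole is a half-infinite cylinder bounded by a closed geodesic. Its lifts are half-planes, and a geodesic that enters one cannot leave it.

**Step 1: a geodesic with the correct ends.** We find $z_1,z_2$ in the regions of Lemma 3 with two properties.

- The geodesic $\gamma$ from $z_1$ to $z_2$ starts progressively for $\theta_1$ and ends progressively for $-\theta_2$.
- The length of $\gamma$ and the values $A_j(z_j)$ are locally bounded on $\mathcal D^\circ\times\mathbb C$, including near $E$.

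For the angular equation take real points inside the cylinders at $\mp1$. The residues are positive, so every direction leading out of a cylinder is progressive.

For the radial equation let $o_j$ be the point where the real interval crosses the boundary of the cylinder at the $j$th horizon. This boundary is not vertical, because the residue is not real. Let $\ell_j$ be the unit speed ray in $X$ that starts at $o_j$ and winds along this boundary in the direction of decreasing $\operatorname{Re}A_j$. If $r_c=\infty$, let $\ell_2$ instead be a ray near the direction $\arg r=\pi/2-\arg\sigma$, starting at a far point $o_2$, on which $A_2(\ell_2(s))=A_2(o_2)-s$.

Put $z_j=\ell_j(n)$ with $n$ large. Then $\gamma$ avoids the open cylinders. The part of $[r_C,r_e]$ outside them is a compact cross-cut. Its first lift met by $\ell_1$ separates $z_1$ from $o_1$ in the complement of the lifted cylinders. The path from $o_1$ through $o_2$ along $\ell_2$ never meets this cross-cut. So $\gamma$ crosses that fixed lift, and contains a point within a distance $C$ of both $o_1$ and $o_2$, with $C$ independent of $n$.

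By angle comparison, $\gamma$ makes an angle at most $\arcsin(C/n)$ at $z_j$ with the segment $[z_j,o_j]$. A large fixed $n$ gives the first property.

The cylinders, $C$ and $n$ can be chosen uniformly on compact subsets of $\mathcal D^\circ\times\mathbb C$. Indeed, there the zeros stay away from the poles of order at least two, and fixed arcs have bounded length. This gives the second property.

**Step 2: vertical segments.** A vertical segment of $\gamma$ is neither the first nor the last. It projects to a simple arc or a simple loop with endpoints at branch points of $\Sigma$. The difference of its two lifts to $\Sigma$ is a cycle $v$ of bounded length with $\operatorname{Re}Z_v=0$.

For an arc, $v$ is essential. A loop is based at a simple zero and has flat angle $\pi$ on one side. The disc on that side has a collar of closed geodesics. By the argument principle, the orders of $q$ in this disc sum to $-2$. So the disc contains either two branch points or none.

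In the first case $v$ is essential. In the second, the only singular point in the disc is one double pole with real residue, and the disc is a half-infinite cylinder. Over $\mathcal D^\circ$ this happens only at $x=\pm1$. Call these loops *exceptional*.

Near a parameter off $E$, the cycles $v$ lie in finitely many homology classes of the punctured torus. To see this, pair them with a basis of closed forms vanishing near the branch points. The pairings are bounded because the lengths are. Thus, off finitely many hypersurfaces $\operatorname{Re}Z_v=0$ with $v$ essential, every vertical segment of $\gamma$ is exceptional.

**Step 3: propagation.** Take parameters off these hypersurfaces. Two consecutive non-vertical segments lie in different sectors, by the angle condition. At a simple zero the corner rule applies.

It remains to pass a simple pole, or a maximal run of exceptional loops. The lift of an exceptional loop is a vertical line. It has a half-plane on one side, and the third vertical ray of each zero on the other.

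In both cases the vertical rays cut a thin outer collar into sectors $W_j=\Psi^jW_0$, $j\in\mathbb Z$, where $\Psi$ is the deck transformation around the pole. By the angle condition, $\gamma$ arrives through one of these sectors and leaves through another. Label them $W_0$ and $W_j$, with $j\ge1$ after replacing $\Psi$ by its inverse if necessary. By (F2),
$$u\circ\Psi^j=\pm j\,u\circ\Psi\pm(j-1)u .$$

Choose $z\in W_0$ on the incoming segment and $\Psi^jz'\in W_j$ on the outgoing one, both at the same small distance $t$ from the vertical boundary. A vertical segment in $W_0$ joins $z$ to $z'$. A progressive path with $\int\operatorname{Re}\theta=2t$ joins $z$ to $\Psi z'$.

By Lemma 2, the first term on the right dominates the second exponentially at $z'$, together with its derivative. This persists for nearby parameters. So $u_1$ follows the outgoing branch at $\Psi^jz'$, and $h\log|u_1|$ has increased by $2t+o(1)$, exactly as on a progressive path.

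Consequently $f_h$, or $g_h$, converges uniformly near the given parameter. As in (3.2), its limit there is
$$\operatorname{Re}A_1(z_1)+\operatorname{Re}A_2(z_2)+\int_\gamma|\operatorname{Re}\theta|.\tag{5.1}$$
The excluded parameters form a null set, so Lemma 5 gives convergence in $L^1_{\rm loc}$. By Step 1 the limit is locally essentially bounded on $\mathcal D^\circ\times\mathbb C$. Being psh, it is locally bounded there. ∎

Let $T=\lim T_h$, so that $T=dd^cg$ if $a\ne0$. If $a=0$, the angular eigenvalues are $h^2l(l+1)$ with $l\ge m$, and
$$T=\int_1^\infty[\lambda=s^2]\,ds .\tag{5.2}$$
This current has locally bounded potentials. In this case every $T_h$ is supported in $\{\operatorname{Re}Y=0\}$, where $Y=i\lambda$.

## 6. Radial and angular periods are independent

**Lemma 8.** *Let $Z$ be an essential radial period. Let $Y$ be an essential angular period, or $Y=i\lambda$ if $a=0$. Then $dZ\wedge dY\not\equiv0$.*

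*Proof.* Suppose that $\rho:=\partial_\sigma Y/\partial_\lambda Y=\partial_\sigma Z/\partial_\lambda Z$ identically. This identity persists under analytic continuation off an algebraic curve. We may therefore fix a generic $\sigma$ in any open set, and continue in $\lambda$.

**Singular values.** Let $a\neq0$. The radial $P$ has a multiple root when $\lambda$ is a critical value of $K^2/\Delta$. The critical points with finite value are the two roots of $K$, the point $\infty$ if $\Lambda>0$, and the roots of
$$b^{-1}(2K'\Delta-K\Delta')=2\omega(br^3-3Mr^2+a^2br+a^2M)+a\Delta'(r).$$
This pencil of cubics has no base point, since a base point would satisfy $\Delta'=r\Delta=0$. So for generic $\sigma$ all these critical points are simple, and all multiple roots of $P$ are double.

For $r$ near $r_e$, $r\ne r_e$, solve the cubic equation for $\omega$. This gives an open set of $\sigma$ and a critical value $\lambda_1(\sigma)=4K'^2\Delta/\Delta'^2\ne0$, with
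$$\lambda_1'(\sigma)=2K\,\partial_\sigma K/\Delta\ne0 .$$
As $r\to r_e$, we have $\lambda_1\to0$ and $\omega\to a/(r_e^2+a^2)$.

The angular $P$ is quadratic in $x^2$. Its singular values are
$$0,\qquad b^2(1-a\omega)^2,\qquad4\alpha-4ab\omega,\qquad-3b^2\omega^2/\Lambda\quad(\text{if }\Lambda>0).$$
The last three are nonzero at $\omega=a/(r_e^2+a^2)$, because $0<r_e$ and $\Lambda r_e^2<3$. So we can arrange that $\lambda_1$ is not an angular singular value.

If $a=0$, take $\lambda_1=\sigma^2(3M)^4/\Delta(3M)$. Then $P$ has a double root at $3M$, and again $\lambda_1'\ne0$.

**Monodromy.** Consider a radial singular value $\lambda_j(\sigma)$ at which the multiple roots are double. Let $\delta_j$ be the vanishing cycle. If there are two, let $\delta_j$ be their sum, oriented so that they are homologous on $\Sigma$. By the Picard–Lefschetz formula, monodromy around $\lambda_j$ adds to a class $v$ a fixed nonzero multiple of $\langle v,\delta_j\rangle\delta_j$.

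The period $Z_{\delta_j}$ is holomorphic near $(\sigma,\lambda_j)$, vanishes on $\lambda=\lambda_j(\sigma)$, and has nonzero $\lambda$-derivative there by the residue theorem. Hence
$$\partial_\sigma Z_{\delta_j}/\partial_\lambda Z_{\delta_j}=-\lambda_j'(\sigma)\quad\text{at }\lambda=\lambda_j .\tag{6.1}$$

Work in the rational homology of the punctured radial torus at a base point. Let $\mathcal V$ be the span of the transports of $\delta_1$ along all paths. It is invariant under monodromy.

The space $\mathcal V$ maps onto $H_1(\Sigma;\mathbb Q)$. Otherwise its image would be an invariant line. The imaginary part of the modular parameter of $\Sigma$, normalized by a generator of that line, would then be a single-valued positive harmonic function on a finitely punctured plane. Such a function is constant, but this one tends to infinity at $\lambda_1$.

Let $\mathcal W=\{v:\partial_\sigma Z_v=\rho\,\partial_\lambda Z_v\}$, the identity being one of germs in $\lambda$. A loop that goes out along any path, circles $\lambda_1$ and returns along that path does not change $Y$. It therefore preserves $\mathcal W$. So a transport of $\delta_1$ lies in $\mathcal W$ as soon as it pairs nontrivially with some element of $\mathcal W$.

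The class of $Z$ lies in $\mathcal W$ and pairs nontrivially with some transport. Hence $\mathcal W$ maps onto $H_1(\Sigma;\mathbb Q)$, and then $\mathcal V\subset\mathcal W$.

If $a=0$, then $\rho=0$, and this already contradicts (6.1) at $\lambda_1$.

**Conclusion for $a\neq0$.** We have $\rho=\partial_\sigma Z_v/\partial_\lambda Z_v$ for every essential $v\in\mathcal V$. So $\rho$ is single-valued and holomorphic off the radial singular values. By invariance, $\mathcal V$ contains every $\delta_j$. Thus $\rho$ is entire in $\lambda$, and $\rho(\lambda_j)=-\lambda_j'$.

For large $\lambda$, a fixed contour around $r_C$ and $r_e$ lifts to an essential cycle. Add a rational combination of small loops around the poles to obtain $v\in\mathcal V$. The periods of these small loops do not depend on $\lambda$. Hence $\partial_\sigma Z_v=O(1)$, while
$$\partial_\lambda Z_v\sim\tfrac12\lambda^{-1/2}\oint dr/\sqrt\Delta,\qquad\oint dr/\sqrt\Delta\neq0 .$$
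So $\rho=O(|\lambda|^{1/2})$, and $\rho$ is constant. The singular value $\lambda=0$ gives $\rho=0$, while $\lambda_1$ gives $\rho\ne0$. This is a contradiction. ∎

## 7. Convergence of the counting measures

**Proposition 9.** *The current $fT$ has locally finite mass, and $\nu_{h,1}\to\nu:=\pi_*(dd^cf\wedge T)$ vaguely on $\mathcal D$, where $dd^cf\wedge T:=dd^c(fT)$.*

*Proof.* By Proposition 6 it suffices to consider a subsequence along which $f_hT_h\to\Theta$. By (P1), $\Theta\le\varphi T$ for every continuous $\varphi\ge f$. Letting $\varphi$ decrease to $f$ shows that $fT$ has locally finite mass and that
$$S:=fT-\Theta\ge0 .$$
Moreover $dd^cS=dd^cf\wedge T-dd^c\Theta$ is a difference of positive measures.

The current $S$ vanishes on any open set where $f_h$ converges uniformly, or where $T_h=0$ for small $h$. By Lemma 4(a), $S=0$ over $\mathcal C$. By (Z), $\pi$ is proper on $\operatorname{supp}S$.

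**The support of $S$.** We use a cutoff argument familiar from support theorems for currents (compare [Ba]). Let $Z$ be holomorphic, $\varphi$ a test function, and $\eta\in C_c^\infty(\mathbb R)$ equal to $t^2$ near $0$. Put $\varphi_\epsilon=\varphi\,\epsilon^2\eta(\operatorname{Re}Z/\epsilon)$. Then
$$\int S\wedge dd^c\varphi_\epsilon=\int\varphi_\epsilon\,dd^cS\longrightarrow0 .$$
The forms $dd^c\varphi_\epsilon$ are bounded. They converge pointwise to a positive constant times $\varphi\,1_{\{\operatorname{Re}Z=0\}}\,i\,dZ\wedge d\bar Z$. Therefore
$$1_{\{\operatorname{Re}Z=0\}}\,S\wedge i\,dZ\wedge d\bar Z=0 .\tag{7.1}$$

Near a point of $(\mathcal D^\circ\times\mathbb C)\setminus E$, Section 5 shows that $S$ is supported on finitely many sets $\{\operatorname{Re}Z=\operatorname{Re}Y=0\}$, with $Z,Y$ as in Lemma 8. Where $dZ\wedge dY\ne0$, the form $i\,dZ\wedge d\bar Z+i\,dY\wedge d\bar Y$ is positive definite. By (7.1), $S$ has no mass on that part of such a set.

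So $S$ is locally supported on finitely many sets $\{dZ\wedge dY=0\}$. These are proper analytic sets by Lemma 8. Adding $E$, we conclude that $\operatorname{supp}S\cap(\mathcal D^\circ\times\mathbb C)$ is pluripolar.

**The minimum principle.** The measure $dd^cS$ is carried by $\operatorname{supp}S$. Over $\mathcal D^\circ$, (P2) shows that $dd^cf\wedge T$ gives this set no mass. Hence $dd^cS\le0$ over $\mathcal D^\circ$.

The push-forward $s=\pi_*S$ is nonnegative and its Laplacian is a measure, so $s\in L^1_{\rm loc}(\mathcal D)$. On $\mathcal D^\circ$ it is superharmonic. Each component of $\mathcal D^\circ$ is a vertical strip or half-plane, and so meets $\mathcal C$, where $s=0$. By the minimum principle $s=0$ on every component.

Thus $s=0$ as a distribution on $\mathcal D$, and $\pi_*dd^c\Theta=\pi_*(dd^cf\wedge T)$. By (2.4) and (Z), the left side is $\lim\nu_{h,1}$. ∎

### Summation over the azimuthal number

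Complex conjugation sends $(\sigma,m)$ to $(-\bar\sigma,-m)$. Let $\nu^*$ be the image of $\nu$ under $\sigma\mapsto-\bar\sigma$. For $\varphi\in C_c(\mathcal D)$, summing over all frequencies gives
$$h^3\sum_j\varphi(h\sigma_j)=h\sum_{k\in h\mathbb Z}\nu_{h,k}(\varphi).$$
For $k=hm>0$, scaling gives $\nu_{h,k}(\varphi)=k^2\nu_{1/m,1}(\varphi(k\,\cdot))$. The terms are uniformly bounded by Proposition 6, and vanish for large $|k|$ by (Z). Proposition 9 and dominated convergence yield
$$h^3\sum_j\varphi(h\sigma_j)\longrightarrow\int_0^\infty k^2\int\varphi(k\sigma)\,d(\nu+\nu^*)(\sigma)\,dk .\tag{7.2}$$

The limit is finite, so $\nu$ has no atom at $0$. Let $\kappa$ be the image of $\frac13|\sigma|^{-3}(\nu+\nu^*)$ under $\sigma\mapsto\sigma/|\sigma|$. In polar coordinates the limit measure in (7.2) is $3\varrho^2\,d\varrho\,d\kappa$.

The bound $N(R)=O(R^3)$ shows that $\kappa$ is finite. It also shows that $\{|\sigma|\le\epsilon R\}$ contributes only $O(\epsilon^3R^3)$ to the counts. This proves parts 2 and 3, part 1 for $\Lambda>0$, and the formula for $C_W$.

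It remains to prove that $1\in\operatorname{supp}\kappa$, and part 1 for Schwarzschild.

## 8. Positivity

Take $k=1$ and $\sigma$ real, positive and large, so that $K>0$ on $[r_e,r_c]$. Let $\lambda_*(\sigma)=\min_{(r_e,r_c)}K^2/\Delta$. By (F3), the radial $P$ has in this interval no zero for $0<\lambda<\lambda_*$, one double zero for $\lambda=\lambda_*$, and two simple zeros for $\lambda>\lambda_*$. In particular $\lambda_*$ is analytic.

As $\sigma\to\infty$,
$$\lambda_*\ge(r_e^2+a^2+o(1))b^2\sigma^2,\qquad H(0)^2=(a^2+o(1))b^2\sigma^2 .$$
So for $\lambda$ near $\lambda_*$ the angular $P$ has exactly two zeros $\pm x_1$ in $(-1,1)$, both simple. The action
$$\mathcal I(\sigma,\lambda)=\int_{-x_1}^{x_1}\sqrt{\lambda D-H^2}\,\frac{dx}D$$
satisfies $\partial_\lambda\mathcal I>0$, and $\mathcal I(\sigma,\lambda_*(\sigma))\to\infty$. Choose a large $\sigma_0\in\mathcal D^\circ$ at which this last function has nonzero derivative. We work near $(\sigma_0,\lambda_*(\sigma_0))$.

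**The angular current.** If $\operatorname{Im}\mathcal I\ne0$, go from the left end to $-x_1$, along the flat segment to $x_1$, and on to the right end. The flat angles at the two corners are close to $3\pi/2$. The corner rule and (3.2) show that $g$ is a pluriharmonic function plus $|\operatorname{Im}\mathcal I|$. Thus
$$T=\frac1\pi\int_{\mathbb R}[\mathcal I=t]\,dt .$$
For $a=0$ this agrees with (5.2).

**The radial action.** Take real parameters with $\lambda\ne\lambda_*(\sigma)$. Both $\theta_1$ and $-\theta_2$ equal $-i|P|^{1/2}dr/\Delta$ near their ends. So there is a progressive path that starts just below the real axis, runs along the interval $\{P>0\}$ if it is nonempty, and ends just above the axis. By (3.2),
$$f=f_0+\int_{r_e}^{r_c}\sqrt{\max(P,0)}\,\frac{dr}\Delta,$$
where $f_0$ is real analytic across $\lambda=\lambda_*$.

Each nearby curve $\{\mathcal I=t\}$ crosses $\lambda=\lambda_*$ transversally at a real point. Along its real points, $f-f_0$ vanishes on one side of the crossing and is positive on the other. So the subharmonic function $f|_{\{\mathcal I=t\}}$ is not real analytic, and hence not harmonic, near the crossing.

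It follows that $dd^cf\wedge T$ has positive mass in every neighbourhood of $(\sigma_0,\lambda_*(\sigma_0))$. Hence $\sigma_0\in\operatorname{supp}\nu$, and $1\in\operatorname{supp}\kappa$.

## 9. The branch cut for Schwarzschild

Let $a=\Lambda=0$. In an annulus $\epsilon\le|h\sigma_j|\le1$, the frequencies with $|k|\le\eta$ number $O(\eta h^{-3})$ as $h\to0$, by Proposition 6. The others have $\lambda\in[\eta^2,L]$. By compactness and the symmetry $\sigma\mapsto-\bar\sigma$, the next lemma shows that no mass concentrates at the cut. This completes the proof of the Theorem. The argument is in the spirit of the monodromy method of [MN].

**Lemma 10.** *Let $\tau,\lambda>0$. For small $h$, $F_h$ has no zeros in a fixed neighbourhood of $(\tau e^{-i\pi/2},\lambda)$.*

*Proof.* At this point $P=r(\tau^2r^3+\lambda(r-2M))$. Its roots are $0$, a root $r_1\in(0,2M)$, and a non-real pair with negative real part. The segment $[0,r_1]$ is vertical.

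On the right half-plane slit along this segment, take the branch with $y>0$ on $(r_1,\infty)$. The function $t=\operatorname{Re}\int_{r_1}\theta$ is single-valued, because the residue at $2M$ is real. It vanishes on the slit and is negative on $(r_1,2M)$. At infinity,
$$t=\tau\operatorname{Re}r+2M\tau\log|r|+O(1)\to+\infty .$$

On $r=is$, $s>0$,
$$(\theta/ds)^2=\frac{\lambda}{s^2+2iMs}+\frac{\tau^2s^2}{(2M-is)^2}.$$
The two terms have arguments $\beta-\pi/2$ and $2\beta$, where $\beta=\arctan(s/2M)$. Their sum is never in $(-\infty,0]$. So $t$ is strictly monotone, and hence positive, on the positive imaginary axis.

The vertical trajectory leaving $r_1$ into the first quadrant is a level curve $t=0$, and the quadrant contains no critical points. By the signs just found, it ends on $(2M,\infty)$. Together with its mirror image it forms a vertical loop around $2M$. The union of this loop and the slit has a thin outer collar on which $t>0$.

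The solution $u_2$ is defined along $\arg r=\pi$. The negative axis is progressive towards $0$, so $u_2$ enters the collar following $-\theta$. Continue clockwise in the collar, letting $t$ decrease to $0$. In this way we reach $r_1/2$ progressively by two routes: directly from above, or from below after passing around the loop.

The two routes give opposite nonzero limits for $h\Delta u_2'/u_2$, uniformly for nearby parameters. If $F_h=0$, then $u_2$ satisfies the horizon condition, so $u_2'/u_2$ is single-valued around $2M$. This is a contradiction. ∎
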